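\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}
\def\C{{\mathbb C}}
\def\D{{\mathbb D}}
\def\T{{\mathbb T}}
\def\BB{{\mathcal B}}
\def\MM{{\mathcal M}}
\def\SSS{{\mathcal S}}
\def\Re{\mathop{\rm Re}\nolimits}
\def\Im{\mathop{\rm Im}\nolimits}
\def\Cl{\mathop{\rm Cl}\nolimits}
\def\Sym{{\rm Sym}_2}
\def\eps{\varepsilon}

\title{Bounded symbols and the cluster value problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The \emph{cluster value problem} asks whether the values that a bounded holomorphic function on the ball of a Banach space takes on a fiber of the spectrum are its cluster values at the underlying point. We show that the answer is negative, already for the three-dimensional space of symmetric $2\times2$ matrices with the operator norm. Among bounded symmetric domains, it is positive exactly for products of Euclidean balls. We also give a counterexample at the origin for an arbitrarily small perturbation of the norm of $\ell^2$.
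\end{abstract}
\maketitle

\section{Introduction}

The cluster value theorem goes back to Schark~\cite{Sch}. It says that the range of $f\in H^\infty(\D)$ on the fiber of the maximal ideal space over $\zeta\in\T$ is the cluster set of $f$ at $\zeta$. Gamelin~\cite{Ga} proved it for products of plane domains, and McDonald~\cite{Mc} for the Euclidean ball and for strongly pseudoconvex domains. It is a weak form of the corona theorem, in which all the data but one are affine functions. Some geometric hypothesis is needed, as is shown by Sibony's domain of holomorphy whose bounded holomorphic functions all extend to a larger domain~\cite{Si}.

Aron, Carando, Gamelin, Lassalle and Maestre~\cite{ACGLM} began the study of the problem on the unit ball $B_X$ of a Banach space. They proved the cluster value theorem for $H^\infty(B_{c_0})$, and for the algebra $A_u(B_{\ell^2})$ of uniformly continuous holomorphic functions. Johnson and Ortega Castillo treated the spaces $C(K)$ with $K$ dispersed~\cite{JO1}, and reduced the separable case to $\ell^1$-sums of finite-dimensional spaces~\cite{JO2}. See also~\cite{CGMS}, which is discussed in Remark~\ref{re:bap}. To our knowledge, no Banach space was known for which the theorem fails, and the question was undecided for general finite-dimensional spaces.

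We prove that the theorem fails for $H^\infty$ of the ball of symmetric $2\times2$ matrices (Theorem~\ref{th:main}). Consequently it fails for the spaces of compact and of bounded operators on a Hilbert space, and for a suitable renorming of every Banach space of dimension at least three. It holds on a bounded symmetric domain if and only if the domain is a product of Euclidean balls (Theorem~\ref{th:class}). A second, independent example shows that in infinite dimensions it can fail at the center of the ball, for a quadratic polynomial (Theorem~\ref{th:hilbert}).

Our approach resembles in outline the construction, by Baranov, Chalendar, Fricain, Mashreghi and Timotin, of truncated Toeplitz operators without bounded symbols~\cite[Section~5]{BCFMT}; for recent completions of that work see~\cite{Lo,Ma}. Their argument has three steps. If bounded symbols always exist, they exist with a uniform bound. A bounded projection takes an arbitrary symbol to a canonical one. Finally, the canonical symbol is computed and found to be too large. In our setting a symbol is a bounded extension of a function given on a hyperplane. The first and last steps are short. For the second we have no projection at hand, and we replace it by an extremal argument.

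Some other ideas should be credited. Reducing a solution of a B\'ezout equation to a more symmetric one is the principle of Cole's counterexample to the corona theorem on Riemann surfaces (see~\cite{Ga2}). Our extremal function, and the attachment of nearly optimal pieces along a boundary, are modeled on Poletsky's disc envelopes~\cite{Po}. The induction that handles one level set at a time was suggested by the partite construction of Ramsey theory~\cite{NR}.

Section~2 fixes notation and describes the matrix ball. In Section~3 we state the two forms of the problem and relate the first to bounded symbols. The passage to canonical symbols occupies Section~4. Section~5 contains the counterexamples, and Section~6 the positive result that completes the classification.

\section{Preliminaries}

\subsection{Fibers and cluster sets}
Let $X$ be a complex Banach space with open unit ball $B_X$, and let $\mathcal A$ be $H^\infty(B_X)$ or $A_u(B_X)$. For $x$ in the closed unit ball of $X^{**}$, the \emph{fiber} $\MM_x$ consists of the characters of $\mathcal A$ whose restriction to $X^*$ is $x$. The \emph{cluster set} $\Cl(f,x)$ consists of the limits of $f$ along nets in $B_X$ that converge weak$^*$ to $x$. One always has $\Cl(f,x)\subset\hat f(\MM_x)$. The \emph{cluster value theorem} holds at $x$ if these sets are equal for every $f\in\mathcal A$.

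Convergence of holomorphic functions on domains in $\C^n$ will mean locally uniform convergence, unless stated otherwise.

\subsection{A matrix ball and its model}
Let $\Sym$ be the space of complex symmetric $2\times2$ matrices with the operator norm, and $B$ its open unit ball. We use the affine coordinates
\[
Z=\begin{pmatrix}-t&w\\ w&1-z\end{pmatrix}.
\]
Their origin is the boundary point $Z_0=\operatorname{diag}(0,1)$. For $t\in\D$ put
\[
Q_t(w)=\frac{|w|^2-\Re(\bar tw^2)}{1-|t|^2}
=\max_{a\in\C}\Re\,(2\bar aw-|a|^2-t\bar a^2).
\]
The maximum is attained at the unique $a$ with $w=a+t\bar a$, and equals $\Re(\bar aw)$. Also $|w|^2/2\le Q_t(w)\le|w|^2/(1-|t|)$. The second formula for $Q_t$ shows that the domain
\[
D=\{(t,w,z)\in\D\times\C^2:\ \Re z>Q_t(w)\}
\]
is convex. For $s>0$ and $a\in\C$ it has the automorphisms
\begin{align*}
\delta_s(t,w,z)&=(t,\sqrt s\,w,sz),\\
T_a(t,w,z)&=(t,\ w+a+t\bar a,\ z+2\bar aw+|a|^2+t\bar a^2).
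\end{align*}
Indeed, $T_a$ preserves $\Re z-Q_t(w)$, and its inverse is $T_{-a}$.

\begin{lem}\label{le:model}
We have $B\subset D$. If $K\subset D$ is compact, then $\delta_s(K)\subset B$ for all small $s$.
\end{lem}

\begin{proof}
With $d=1-|t|^2$, a computation gives
\[
d\det(I-Z^*Z)=(d-|w|^2)^2-|d(1-z)-\bar tw^2|^2 .
\]
Hence $Z\in B$ if and only if $|t|<1$ and $|1-z-\bar tw^2/d|<1-|w|^2/d$. Replacing the modulus by the real part gives the inequality that defines $D$. On $\delta_s(K)$ the latter holds with a margin of order $s$, while the modulus and the real part differ by $O(s^2)$.
\end{proof}

\subsection{Periodic functions}
Put $q=e^{-z}$. We identify the bounded holomorphic functions on $D$ of period $2\pi i$ in $z$ with the bounded holomorphic functions on
\[
W=\{(t,w,q)\in\D\times\C^2:\ |q|<e^{-Q_t(w)}\}.
\]
We write $W_t$ for the slice of $W$ over $t$. Note that
\begin{equation}\label{eq:decay}
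|q|\le e^{-|w|^2/2}\quad\text{on }\overline W .
\end{equation}
The maps $T_a$ act on $W$, and $(t,w,q)\mapsto(t,\sqrt n\,w,q^n)$ maps $W$ into itself. In these coordinates
\begin{equation}\label{eq:leaf}
T_a(t,0,\zeta)=(t,\ a+t\bar a,\ \zeta e^{-|a|^2-t\bar a^2}).
\end{equation}
For fixed $t\in\D$ this is a homeomorphism of $\C\times\overline\D$ onto $\overline{W_t}$, which takes $\C\times\T$ onto $\partial W_t$.

A holomorphic function $F$ on $W$ will be called \emph{regular} if it extends continuously to $\overline W$ and
\[
|F(t,w,q)-\beta(t)|\le C|q|^\gamma
\]
for some $C,\gamma>0$ and some $\beta$ in the disc algebra $A(\D)$. We call $\beta$ the \emph{base} of $F$. By~\eqref{eq:decay}, regular functions are uniformly continuous, and composition with $T_a$ preserves regularity and the base. For $v=(a,\zeta)\in\C\times\T$ we define $F_v\in A(\D)$ by
\[
F_v(t)=F(T_a(t,0,\zeta)).
\]

\subsection{Two families of multipliers}\label{ss:mult}
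For $t_0\in\D$, a finite set $\Lambda\subset\T$, and $0<|\omega|<1$, put
\[
\rho_\eps(t)=\prod_{\lambda\in\Lambda}\Big(\frac{1-\bar\lambda t}{1-\bar\lambda t_0}\Big)^{\eps},
\qquad
\chi_\omega(t)=\frac{\log(1-\bar\omega t)}{\log(1-|\omega|^2)} .
\]
Both functions are in $A(\D)$. We have $\rho_\eps=0$ on $\Lambda$, $\rho_\eps(t_0)=1$ and $\chi_\omega(\omega)=1$. As $\eps\to0^+$ and $|\omega|\to1$, we have $\rho_\eps\to1$ and $\chi_\omega\to0$ in $\D$. Moreover, their values on all of $\overline\D$ eventually lie in any given neighborhood of $[0,1]$.

\section{The cluster value problem and bounded symbols}

The problem has the following two forms.

\begin{question}
Does the cluster value theorem hold for $H^\infty(B_X)$ at every point, for every Banach space $X$? Does it hold at least when $\dim X<\infty$?
\end{question}

\begin{question}
Does it hold for $A_u(B_X)$ at every point, for every $X$?
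\end{question}

We now translate Question~1 for $X=\Sym$. Put $R(t)=1+100|t|$. Let $\BB$ be the set of holomorphic functions $F$ on $D$ with $|F(t,w,z)|\le R(t)$. It is compact and metrizable. A \emph{symbol} for $F\in\BB$ is a holomorphic function $G$ on $D$ such that
\[
(2-F)\,G=1\quad\text{on }D\cap\{t=0\}.
\]
Thus a symbol is determined only up to a multiple of $t$. We call it \emph{canonical} if
\[
J(F,G):=\partial_wF\,\partial_zG-\partial_zF\,\partial_wG
\]
vanishes identically. Near a point where $(\partial_wF,\partial_zF)\neq0$, this means that $G$ is a function of $t$ and $F$.

\begin{prop}\label{pr:uniform}
If the cluster value theorem holds for $H^\infty(B)$ at $Z_0$, then there is $M$ such that every $F\in\BB$ has a symbol bounded by $M$.
\end{prop}

\begin{proof}
The functions $F\cdot(z/(1+z)^2)^\eps$, with $F\in\BB$ and $\eps>0$, are dense in $\BB$. Each tends to zero as $z\to0$ or $z\to\infty$, uniformly in $t,w$. Take a dense sequence $(F_n)_{n\ge1}$ of such functions, in which each term occurs infinitely often. Choose $A_n\ge n$ so that $|F_n|\le2^{-n-1}$ outside $\{1/A_n\le|z|\le A_n\}$.

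Let $s_n$ decrease to zero so fast that the sets $\{s_n/A_n\le|z|\le s_nA_n\}$ are disjoint, and $\sum_{j<n}|F_j\circ\delta_{1/s_j}|<2^{-n}$ on the $n$th of them. Then $f=\sum_nF_n\circ\delta_{1/s_n}$ satisfies
\[
|f|\le R+\tfrac12,\qquad f\circ\delta_{s_n}-F_n\to0 .
\]
Restrict $f$ to $B$. Its cluster values at $Z_0$ have modulus at most $3/2$. By hypothesis, no character annihilates all of $2-f$, $t$, $w$, $z$. Hence
\[
(2-f)g+tg_1+wg_2+zg_3=1
\]
for some $g,g_1,g_2,g_3\in H^\infty(B)$. Given $F\in\BB$, pass to a subsequence along which $f\circ\delta_{s_n}\to F$. By Lemma~\ref{le:model} and Montel's theorem we may also assume $g\circ\delta_{s_n}\to G$ in $D$. Then $G$ is a symbol for $F$, bounded by $M=\|g\|_\infty$.
\end{proof}

Canonical symbols, on the other hand, can be ruled out by the argument used for Hartogs figures.

\begin{prop}\label{pr:hartogs}
The function $F=e^{-z}(\frac12+100tw)$ belongs to $\BB$ and has no bounded canonical symbol.
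\end{prop}

\begin{proof}
By~\eqref{eq:decay}, $F\in\BB$. Suppose that $G$ is a canonical symbol with $|G|\le M$. Taking a limit of averages of its translates by $2\pi i\mathbb Z$, we may assume that $G$ is periodic. Write
\[
F=q\,h(t,w),\qquad G=\sum_{k\ge0}g_k(t,w)q^k,\qquad |g_k(t,w)|\le Me^{kQ_t(w)}.
\]
The equation $J(F,G)=0$ gives $h\,\partial_wg_k=kg_k\,\partial_wh$. Therefore $g_k=\gamma_k(t)h^k$, where $\gamma_k(t)=2^kg_k(t,0)$ is holomorphic in $\D$. For $|t|=1/2$ we have $|h(t,1)|\ge49$ and $Q_t(1)\le2$, so $|\gamma_k(t)|\le M6^{-k}$. The same bound then holds at $t=0$. But $G=1/(2-F)$ there, so $\gamma_k(0)=2^{-k-1}$. This is impossible for large $k$.
\end{proof}

\section{Passing to canonical symbols}

The following result plays a role similar to that of the projection estimate in~\cite[Lemma~5.2]{BCFMT}.

\begin{prop}\label{pr:canonical}
If every $F\in\BB$ has a symbol bounded by $M$, then every $F\in\BB$ has a canonical symbol bounded by $M$.
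\end{prop}

We shall impose the equation $J(F,G)=0$ on one level set at a time.

\subsection{An extremal function}
Let $L$ be a finite subset of $\D\times\frac14\D$. An \emph{$L$-symbol} for $F\in\BB$ is a symbol $G$ with $|G|\le M$ such that $J(F,G)=0$ at all points where $(t,F)\in L$. We use three properties of this notion.
\begin{itemize}
\item The $L$-symbols for $F$ form a convex set.
\item The notion is preserved when $F$ and $G$ are composed with an automorphism of $D$ that preserves $t$.
\item It is \emph{closed}: if $G_n$ is an $L$-symbol for $F_n$, with $F_n\to F$ and $G_n\to G$, then $G$ is an $L$-symbol for $F$.
\end{itemize}
To check the last one, take a point where $(t,F)\in L$. If $\partial_wF=\partial_zF=0$ there, then $J(F,G)=0$. Otherwise, by Hurwitz's theorem, it is a limit of points at which $(t,F_n)$ takes the same value.

Until the end of Subsection~\ref{ss:connect}, we fix $L$ and \emph{assume that every $F\in\BB$ has an $L$-symbol}. We also fix $(t_0,c)\in\D\times\frac14\D$, and let $o=(t_0,0,0)\in W$.

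For periodic $F\in\BB$, let $\SSS(F)$ be the set of its periodic $L$-symbols. It is compact, and it is nonempty by averaging over translates. Put
\[
m(F)=\max\{\Re G(o):\ G\in\SSS(F)\}.
\]
By closedness, $m$ is upper semicontinuous.

Call $F$ \emph{admissible} if it is regular and $\sup_W(|F|-R)<0$. This applies in particular to functions $\beta\in A(\D)$ of $t$ alone. If $F$ is admissible, so are its base and all the functions $F_v$. For admissible $\beta\in A(\D)$ put
\[
u(\beta)=\inf\{m(F):\ F\text{ admissible with base }\beta\}.
\]
If $\beta'$ is uniformly close to $\beta$, then $F+\beta'-\beta$ is admissible with base $\beta'$. It follows that $u$ is upper semicontinuous for the uniform norm.

\begin{lem}\label{le:attach}
Let $F$ be admissible with base $\beta$. Let $E\subset\C\times\T$ be compact, and suppose that $u(F_v)<\kappa$ for all $v\in E$. Then there is $G\in\SSS(F)$ such that $\Re G(o)\ge u(\beta)$ and
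\[
\limsup_{W_{t_0}\ni x\to T_a(t_0,0,\zeta)}\Re G(x)\le\kappa\qquad\text{for all }(a,\zeta)\in E .
\]
\end{lem}

\begin{proof}
\emph{Step 1: local choices.}
For each $v\in E$ choose a regular $h$ with base $0$ such that $F_v+h$ is admissible and $m(F_v+h)<\kappa$. By convexity, the functions $F_v+sh$, $0\le s\le1$, are admissible with a common margin. Now use the continuity of $v\mapsto F_v$, the upper semicontinuity of $m$, and the compactness of $E$. We obtain finitely many such functions $h_j$, open discs $O_j\subset\C$, open arcs $I_j\Subset I_j'\subset\T$, a compact set $K\subset\D$ and $\eta>0$ with the following properties. The sets $O_j\times I_j$ cover $E$, we have $|F|\le R-\eta$, and for all $v\in O_j\times I_j'$:
\begin{enumerate}
\item[(a)] $|F_v+sh_j|\le R-\eta$ on $W$ for $0\le s\le1$;
\item[(b)] $m(F_v+\sigma h_j)<\kappa$ whenever $\sigma\in A(\D)$, $|\sigma-1|<\eta$ on $K$, and $F_v+\sigma h_j\in\BB$.
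\end{enumerate}

\emph{Step 2: attaching the functions $h_j$.}
Choose finitely many distinct points $a_l$, each assigned to a disc $O_{j(l)}$ containing it. Let $\Lambda$ be the finite set of solutions $t$ of the equations
\[
a_l+t\bar a_l=a_k+t\bar a_k,\qquad l\ne k.
\]
Then $\Lambda\subset\T$. Take $\rho=\rho_\eps$ from Subsection~\ref{ss:mult}, and trigonometric polynomials $\theta_j$ with $0\le\theta_j\le1$ on $\T$. Choose $\eps$ small, and $\theta_j$ close to $1$ on $I_j$ and close to $0$ off $I_j'$. By (a) and (b) we can arrange that the functions
\[
H_{l,\zeta}=F_{(a_l,\zeta)}+\theta_{j(l)}(\zeta)\,\rho\,h_{j(l)}
\]
satisfy
\begin{equation}\label{eq:H}
|H_{l,\zeta}|\le R-\eta/2\quad(\zeta\in\T),\qquad m(H_{l,\zeta})<\kappa\quad(\zeta\in I_{j(l)}).
\end{equation}
Write $T_{-a_l}(t,w,q)=(t,w_l,q_l)$, regard $\theta_j$ as a Laurent polynomial, and put
\[
F_n=F+\rho(t)\sum_l\theta_{j(l)}(q_l)\,h_{j(l)}(t,\sqrt n\,w_l,q_l^n).
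\]
The $l$th added term is at most $C|\rho(t)|\,|q_l|^{\gamma n-d}$ in modulus, with $C,\gamma,d>0$ independent of $n$. So for large $n$ the function $F_n$ is regular with base $\beta$, and $F_n\to F$.

We claim that $F_n$ is admissible for large $n$. Take points $x_n\in W$, and pass to a subsequence along which every $q_l(x_n)$ converges. If this limit lies in $\D$, the $l$th term tends to zero. If it lies on $\T$, then $w_l(x_n)\to0$ by~\eqref{eq:decay}. If the second case occurs for two indices, then $t(x_n)$ tends to a point of $\Lambda$, where $\rho$ vanishes, and all added terms tend to zero. If it occurs for just one index, with $q_l(x_n)\to\zeta$, then
\[
F_n(x_n)=H_{l,\zeta}(t,\sqrt n\,w_l,q_l^n)+o(1),
\]
the coordinates being evaluated at $x_n$. In every case $\limsup\,(|F_n|-R)(x_n)\le-\eta/2$. This proves the claim.

By the definition of $u$, there are $G_n\in\SSS(F_n)$ with $\Re G_n(o)\ge u(\beta)$. Along a subsequence $G_n\to G\in\SSS(F)$, and $\Re G(o)\ge u(\beta)$.

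\emph{Step 3: boundary values of $G$.}
Fix $l$, and put $g_n(q)=G_n(T_{a_l}(t_0,0,q))$ and $g=\lim g_n$. Let $\zeta\in I_{j(l)}$ be a Lebesgue point of the boundary function of $g$. We show that $\Re g(\zeta)\le\kappa$.

For $\omega^n=1$ define $\psi_{n,\omega}:D\to W$ by
\[
\psi_{n,\omega}(t,w,z)=T_{a_l}(t,\ w/\sqrt n,\ \omega e^{-z/n}).
\]
It lifts to an automorphism of $D$ preserving $t$. Hence $G_n\circ\psi_{n,\omega}$ is an $L$-symbol for $F_n\circ\psi_{n,\omega}$. As $n\to\infty$ and $\omega\to\zeta$, we have $F_n\circ\psi_{n,\omega}\to H_{l,\zeta}$. Indeed, for $k\ne l$ the function $w_k\circ\psi_{n,\omega}$ stays away from zero on compact subsets of $D$, so the $k$th term disappears.

Let $\Sigma$ be the compact convex set of all $L$-symbols for $H_{l,\zeta}$. By closedness and Montel's theorem, $G_n\circ\psi_{n,\omega}$ lies in any given convex neighborhood of $\Sigma$ once $n$ is large and $\omega$ is near $\zeta$.

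Let $I$ be a small arc centered at $\zeta$. Average $G_n\circ\psi_{n,\omega}$ over the $n$th roots of unity $\omega\in I$, and let $\Gamma_I$ be a limit of these averages along a subsequence. Translation of $z$ by $2\pi i$ replaces each $\omega$ by its neighbor, so $\Gamma_I$ is periodic. Moreover,
\[
\Gamma_I(o)=\int_0^{2\pi}\Gamma_I(t_0,0,1+is)\,\frac{ds}{2\pi}
=\lim_n\frac1{|I|}\int_Ig_n(e^{-1/n}\xi)\,|d\xi|
=\frac1{|I|}\int_Ig(\xi)\,|d\xi|,
\]
since $g_n(e^{-1/n}\,\cdot)\to g$ weak$^*$ in $L^\infty(\T)$. Let $I$ shrink to $\zeta$. Any limit $\Gamma$ of the functions $\Gamma_I$ is periodic and belongs to $\Sigma$. By~\eqref{eq:H},
\[
\Re g(\zeta)=\Re\Gamma(o)\le m(H_{l,\zeta})<\kappa .
\]

\emph{Step 4: conclusion.}
Let $\mu_j(q)$ be the harmonic measure of $\T\setminus I_j$ at $q$. By Step~3,
\begin{equation}\label{eq:poisson}
\Re G(T_a(t_0,0,q))\le\kappa+(M+|\kappa|)\,\mu_j(q),\qquad q\in\D,
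\end{equation}
for all the chosen pairs $(a,j)=(a_l,j(l))$. Take pairwise disjoint countable dense subsets of the discs $O_j$. Apply the construction to finite sets exhausting them, and take a limit of the resulting functions in $\SSS(F)$. By continuity, this limit satisfies~\eqref{eq:poisson} for all $j$ and all $a\in O_j$. The lemma follows.
\end{proof}

\subsection{Dependence on the base}
The next lemma is where $D$ differs from the product of a disc and a Euclidean ball. What matters is the term $t\bar a$ in~\eqref{eq:leaf}.

\begin{lem}\label{le:steer}
If $\beta\in A(\D)$ is admissible and $\beta(t_0)=c$, then $u(\beta)\le u(c)$, where $c$ also denotes the constant function.
\end{lem}

\begin{proof}
For small $\eps>0$ consider the disc $\Delta=\{w=\eps q\}\cap W_{t_0}$, which contains $o$. Let $E\subset\C\times\T$ correspond to its boundary under~\eqref{eq:leaf}. The polynomial
\[
h=\eps^{-1}(1-|t_0|^2)\,q\,(w-\eps q)+\bar t_0(t-t_0)\,q^2
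\]
is regular with base $0$. Let $v=(a,\zeta)\in E$ correspond to the point $(t_0,\eps q_0,q_0)$. Then
\[
|q_0|=1+O(\eps^2),\qquad \bar a=\frac{\eps(\bar q_0-\bar t_0q_0)}{1-|t_0|^2}.
\]
At the point $T_a(t,0,\zeta)$ we have $w=\eps q_0+(t-t_0)\bar a$ and $q=q_0e^{-(t-t_0)\bar a^2}$. Thus $w-\eps q=(t-t_0)(\bar a+O(\eps^3))$, and
\[
h_v(t)=(t-t_0)\,\xi_v(t),\qquad \xi_v=|q_0|^2+O(\eps^2)=1+O(\eps^2),
\]
uniformly for $t\in\overline\D$ and $v\in E$. Fix $\eps$ so that $|\xi_v-1|\le1/4$.

For $0<\eta\le1/2$, let $\mathcal K$ be the set of $\beta\in A(\D)$ with $\beta(t_0)=c$ and $|\beta|\le R-\eta$. The quotients $(\beta-c)/(t-t_0)$ are uniformly bounded for $\beta\in\mathcal K$. So there is $s\in(0,1)$ such that
\[
F=\beta-s\,\frac{\beta-c}{t-t_0}\,h
\]
is admissible, with base $\beta$, for every $\beta\in\mathcal K$. For $v\in E$ we have
\[
F_v-c=(1-s\xi_v)(\beta-c),\qquad |1-s\xi_v|\le1-3s/4 .
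\]
Also $|F_v|\le(1-3s/4)(R-\eta)+5s/16\le R-\eta$, so $F_v\in\mathcal K$.

Lemma~\ref{le:attach} and the maximum principle on $\Delta$ give $u(\beta)\le\sup_{v\in E}u(F_v)$. Consequently the function
\[
U(r)=\sup\{u(\beta):\ \beta\in\mathcal K,\ \|\beta-c\|_\infty\le r\}
\]
satisfies $U(r)\le U((1-3s/4)r)$. Iterating, and using the upper semicontinuity of $u$ at $c$, we get $U(r)\le u(c)$ for all $r$. Since $\eta$ is arbitrary, the proof is complete.
\end{proof}

\begin{lem}\label{le:level}
Let $F$ be admissible with base $c$. There is $G\in\SSS(F)$ such that, in $W_{t_0}$,
\[
\Re G\ge u(c)\ \text{ on }\{q=0\},\qquad \Re G\le u(c)\ \text{ on }\{F=c,\ q\ne0\}.
\]
\end{lem}

\begin{proof}
Let $E_N\subset\C\times\T$ correspond to the points of $\partial W_{t_0}$ at which $F=c$ and $|w|\le N$. By Lemma~\ref{le:steer}, we may apply Lemma~\ref{le:attach} to $E_N$ with $\kappa=u(c)+1/N$. Let $G_N$ be the resulting function.

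Apply the maximum principle to $\Re G_N+N^{-1}\log|q|$ on the analytic set $\{F=c,\ |w|<N\}\cap W_{t_0}$. By~\eqref{eq:decay}, this function is at most $M-N/2$ where $|w|=N$. Hence, for large $N$, it is at most $u(c)+1/N$ on the whole set.

A limit $G$ of the functions $G_N$ therefore satisfies the second inequality, and $\Re G(o)\ge u(c)$. Finally, $G(t_0,w,0)$ is independent of $w$ by Liouville's theorem.
\end{proof}

\subsection{Connecting a level set}\label{ss:connect}
Put $L'=L\cup\{(t_0,c)\}$. We shall use the following consequence of convexity. If $\sup(|F|-R)<0$, then the same is true of $c+\sigma(F-c)$, for any function $\sigma$ with values close enough to $[0,1]$.

\begin{lem}\label{le:connect}
Every admissible $F$ with base $c$ has an $L'$-symbol.
\end{lem}

\begin{proof}
If $F\equiv c$ on $W_{t_0}$, any $L$-symbol will do. Otherwise let $V$ be an irreducible component of the curve $\{F=c\}\cap W_{t_0}$, other than $\{q=0\}$. Its closure meets $\partial W_{t_0}$. For if not, $|q|$ would attain its maximum on $V$ by~\eqref{eq:decay}; then $q$ would be a nonzero constant on $V$, and $V$ would be compact. Thus $V$ contains points $x=T_a(t_0,0,\omega)$ with $|\omega|$ arbitrarily close to $1$.

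We join $V$ to $\{q=0\}$ by a small change of $F$. Put $p=q\exp(w^2/(1+t))$. Writing $w=b+t\bar b$, we have
\begin{equation}\label{eq:strip}
Q_t(w)-\Re\frac{w^2}{1+t}=2(\Im b)^2\,\Re\frac{1-t}{1+t}\ge0 .
\end{equation}
Therefore $p_a=p\circ T_{-a}$ satisfies $|p_a|\le|q|e^{Q_t(w)}<1$ on $W$, and $p_a(x)=\omega$. By~\eqref{eq:strip}, the curve $S=\{p_a=\omega\}\cap W_{t_0}$ is a graph over an infinite strip in the $w$-plane. It contains $x$ and does not meet $\{q=0\}$.

Take $\rho_\eps$ with $\Lambda=\{-1\}$, and a point of $S$ with $w$-coordinate $w_*\neq0$. Put
\[
\widetilde F=c+(F-c)\,\big(1-\rho_\eps(t)\chi_\omega(p_a)\big)\,(1-w/w_*).
\]
This function is regular with base $c$; the factor $\rho_\eps$ removes the discontinuity of $\chi_\omega(p_a)$ at $t=-1$. Choose first $\eps$ small and $|\omega|$ close to $1$, and then $|w_*|$ large. The middle factor has values near $[0,1]$, and is close to $1$ on any given compact subset of $W$. The last factor causes a uniformly small change, because $w(F-c)$ is bounded. So $\widetilde F$ is admissible, and as close to $F$ as we wish on compact sets. Its level set $\{\widetilde F=c\}\cap W_{t_0}$ contains that of $F$, the curve $S$, and the disc $\{w=w_*\}\cap W_{t_0}$.

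Enumerate the components in question as $V_1,V_2,\dots$. Perform this operation successively for the first $k$ of them (for all, if there are fewer), obtaining admissible functions $F_k\to F$. Let $G_k\in\SSS(F_k)$ be given by Lemma~\ref{le:level}. Fix $j\le k$, with its associated curve $S$ and disc $\{w=w_*\}$. On these two curves and on $V_j$ we have $\Re G_k\le u(c)$, and equality holds at the center of the disc. By the maximum principle, $G_k$ is constant on the disc, then on $S$, and then on $V_j$.

A limit $G\in\SSS(F)$ of the functions $G_k$ is thus constant on every $V_j$. Hence $J(F,G)=0$ at all points of $D$ where $(t,F)=(t_0,c)$.
\end{proof}

\begin{lem}\label{le:dense}
Every $F\in\BB$ has an $L'$-symbol.
\end{lem}

\begin{proof}
By closedness, we may replace $F$ by approximations. Since $D$ is convex and contains $(0,0,1)$, the functions $sF(st,sw,sz+1-s)$, $0<s<1$, are continuous on $\overline D$. So we may assume that $F$ is continuous on $\overline D$ and $\sup(|F|-R)<0$.

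Next multiply $F-c$ by $(1+z)^{-\eps}$, which has values near $[0,1]$. Now $F-c$ tends to zero as $z\to\infty$. A further multiplication by $e^{-\gamma z}(1+\gamma z)^{-2}$, with $\gamma$ small, changes it uniformly little. We may therefore assume in addition that $h=F-c$ satisfies
\[
|h|\le Ce^{-\gamma\Re z}(1+|z|)^{-2}.
\]
Put
\[
F_n=c+\sum_{k\in\mathbb Z}h\big(t,\sqrt n\,w,\ n(z+2\pi ik)\big).
\]
This function is periodic and regular with base $c$. At each point, the terms other than one with the smallest $|\Im z+2\pi k|$ have total size $O(n^{-2})$. So $F_n$ is admissible for large $n$, and $F_n\circ\delta_{1/n}\to F$. It remains to apply Lemma~\ref{le:connect} to $F_n$ and use closedness.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:canonical}}
By hypothesis, every $F\in\BB$ has an $L$-symbol when $L=\emptyset$. By Lemma~\ref{le:dense} and induction, the same holds for every finite $L\subset\D\times\frac14\D$, with the same $M$. For fixed $F$, the sets of $L$-symbols are compact and have the finite intersection property. Let $G$ belong to all of them. Then $J(F,G)=0$ on the open set $\{|F|<1/4\}$, so $G$ is canonical if this set is nonempty. This applies to $F\cdot(1+z)^{-\eps}$ for every $F\in\BB$. Letting $\eps\to0$ gives the general case. \qed

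\section{Counterexamples}

We can now answer both parts of Question~1.

\begin{thm}\label{th:main}
Let $B$ be the unit ball of the space of complex symmetric $2\times2$ matrices with the operator norm. The cluster value theorem fails for $H^\infty(B)$ at $Z_0=\operatorname{diag}(0,1)$.
\end{thm}

\begin{proof}
Otherwise Propositions~\ref{pr:uniform} and~\ref{pr:canonical} would give a bounded canonical symbol for every $F\in\BB$, contrary to Proposition~\ref{pr:hartogs}.
\end{proof}

\begin{cor}\label{co:complemented}
The cluster value theorem fails for $H^\infty(B_X)$ whenever $X$ has a projection of norm one onto an isometric copy of $\Sym$. In particular, it fails:
\begin{enumerate}
\item for the compact, and for the bounded, operators between two Hilbert spaces of dimension at least two;
\item for some equivalent norm on every Banach space of dimension at least three.
\end{enumerate}
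\end{cor}

\begin{proof}
Let $\pi$ be the projection. Take $f\in H^\infty(B)$ and $\varphi\in\MM_{Z_0}$ with $\varphi(f)\notin\Cl(f,Z_0)$. The character $g\mapsto\varphi(g|_B)$ of $H^\infty(B_X)$ lies over $Z_0$ and takes the value $\varphi(f)$ at $f\circ\pi$. Since $\pi$ has finite rank, $\Cl(f\circ\pi,Z_0)\subset\Cl(f,Z_0)$. This proves the first assertion.

For (1), compress to a $2\times2$ corner and average with the transpose. For (2), split off a three-dimensional subspace and take an $\ell^\infty$-sum.
\end{proof}

In finite dimensions Question~2 has a positive answer, since the spectrum of $A_u(B_X)$ is the closed ball. For an infinite-dimensional counterexample we use the same scheme. This time the passage to a canonical representative is a linear map, obtained by taking limits along the vectors in the next lemma. Such vectors are familiar from the study of symmetric polynomials~\cite{NS,AAGZ}.

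\begin{lem}\label{le:odd}
There is a net $(k_\nu)$ of unit vectors in $\ell^2$, with nonnegative coordinates, such that $S(k_\nu)\to0$ for every continuous homogeneous polynomial $S$ of odd degree.
\end{lem}

\begin{proof}
It is enough to make finitely many such polynomials small at one such vector. Let $S$ be one of them, of degree $d$, and let $m=(m_1,\dots,m_r)$ be positive integers with sum $d$. By Ramsey's theorem we may pass to an infinite set of indices on which the coefficient of $y_{j_1}^{m_1}\cdots y_{j_r}^{m_r}$, $j_1<\dots<j_r$, tends to a limit $c_m$ as $j_1\to\infty$. We do this for all the given $S$ and all $m$.

Suppose that some $m_i=1$. With the other indices fixed, the coefficient is the value at the basis vector $e_{j_i}$ of a linear functional of norm at most $C=C(S)$. Leave room for $N$ choices of $j_i$, and let all indices tend to infinity. Bessel's inequality gives $N|c_m|^2\le C^2$, so $c_m=0$.

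Since $d$ is odd, every remaining $m$ has $r\le(d-1)/2$. Let $k=n^{-1/2}\sum_{j\in A}e_j$, where $A$ consists of $n$ sufficiently large indices from our set. Then $S(k)=O(n^{(d-1)/2}n^{-d/2})=O(n^{-1/2})$.
\end{proof}

\begin{thm}\label{th:hilbert}
For every $\eps\in(0,1)$ there are a norm on $\ell^2$ with
\[
(1-\eps)\|x\|_2\le\|x\|\le(1+\eps)\|x\|_2
\]
and a continuous homogeneous quadratic polynomial $P$ such that $\hat P(\MM_0)\ne\Cl(P,0)$. This holds both for $H^\infty$ and for $A_u$ of the new unit ball.
\end{thm}

\begin{proof}
For $v\in\ell^2$ put $\alpha(v)=\sum v_j|v_j|$. On $X=\ell^2\oplus\C$ define
\[
N(y,t)=\sup_{\|v\|_2=1}\Big|\sum v_jy_j+\eps t\,\alpha(v)\Big|,\qquad
\|(y,t)\|=\big(N(y,t)^2+|t|^2\big)^{1/2}.
\]
Then $N$ is a seminorm and $|N(y,t)-\|y\|_2|\le\eps|t|$, which gives the stated bounds. Put $P(y,t)=\sum y_j^2$. Along a weakly null net in $B_X$ we have $t\to0$, and hence $\limsup\|y\|_2\le1$. Thus $\Cl(P,0)\subset\overline\D$.

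Let $k$ be a unit vector with nonnegative coordinates. In the supremum defining $N(k,t)$ we may rotate $v$ so that $b=\sum v_jk_j\ge0$. With $d=\|v-k\|_2$, we have $b=1-d^2/2$ and $|\alpha(v)-b|=|\sum v_j(|v_j|-k_j)|\le d$. For $|t|\le1/2$ it follows that
\[
|b+\eps t\,\alpha(v)|\le(1-d^2/2)\,|1+\eps t|+|t|d\le|1+\eps t|+|t|^2 .
\]
Hence, with an absolute constant $C$,
\begin{equation}\label{eq:norm}
\|(k,t)\|\le1+\eps\Re t+C|t|^2,\qquad |t|\le1/2 .
\end{equation}

Pass to a universal subnet of the net in Lemma~\ref{le:odd}. Let $f\in H^\infty(B_X)$ have homogeneous expansion $\sum f_n$, so that $|f_n(x)|\le\|f\|_\infty\|x\|^n$. Put
\[
p_n(s,t)=\lim_\nu f_n(sk_\nu,t).
\]
This polynomial is homogeneous of degree $n$, and it is even in $s$ by Lemma~\ref{le:odd}. So $|p_n(1,t)|=|p_n(1,-t)|$, and~\eqref{eq:norm} yields
\[
|p_n(1,t)|\le\|f\|_\infty\big(1-\eps|\Re t|+C|t|^2\big)^n .
\]
On a sufficiently small circle $|t|=r$, the expression in parentheses has geometric mean $\mu<1$. Since $\log|p_n(1,\cdot)|$ is subharmonic, $|p_n(1,0)|\le\|f\|_\infty\mu^n$.

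Fix $1<s<1/\mu$ and define
\[
\varphi(f)=\sum_{n\ge0}s^n\lim_\nu f_n(k_\nu,0).
\]
The series converges absolutely, so the Cauchy product formula shows that $\varphi$ is a character of $H^\infty(B_X)$. It vanishes on $X^*$ by Lemma~\ref{le:odd}, and $\varphi(P)=s^2>1$. Its restriction to $A_u(B_X)$ has the same properties.
\end{proof}

\begin{rem}\label{re:bap}
It is stated in~\cite{CGMS} that the cluster value theorem holds for $A_u(B_X)$ whenever $X^*$ has the bounded approximation property. Theorem~\ref{th:hilbert} is incompatible with that statement. We have not located the source of the discrepancy, and have therefore kept the proof above elementary and self-contained. Theorems~\ref{th:main} and~\ref{th:class} concern $H^\infty$. They do not depend on Theorem~\ref{th:hilbert} and do not conflict with that statement.
\end{rem}

\section{Positive results}

We take bounded symmetric domains in their Harish-Chandra realization, in which they are unit balls of finite-dimensional Banach spaces. The positive half of the next theorem follows the localization method of~\cite{Ga,Mc}. It uses two classical facts about a Euclidean ball $\Omega$, due to Leibenson and to Henkin and Romanov (see~\cite[Sections 6.6 and 16.7]{Ru}).
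\begin{enumerate}
\item[(A)] For $x\in\Omega$ there are bounded linear operators $D_i$ on $H^\infty(\Omega)$ with $f-f(x)=\sum_i(z_i-x_i)D_if$.
\item[(B)] There is a linear operator $K$ that solves $\bar\partial K\omega=\omega$ for bounded, smooth, $\bar\partial$-closed $(0,1)$-forms $\omega$ on $\Omega$, with $\|K\omega\|_{C^{1/2}(\overline\Omega)}\le C\|\omega\|_\infty$.
\end{enumerate}

\begin{thm}\label{th:class}
For a bounded symmetric domain $\Omega$ the following are equivalent:
\begin{enumerate}
\item[(i)] the cluster value theorem holds for $H^\infty(\Omega)$ at every point of $\overline\Omega$;
\item[(ii)] $\Omega$ is a product of Euclidean balls.
\end{enumerate}
\end{thm}

\begin{proof}
Suppose that (ii) fails. Then $\Omega$ has an irreducible factor of rank at least two. We use standard facts from the structure theory of these domains~\cite{Loos}. The Peirce $2$-space of a tripotent of rank two in that factor is the range of a contractive projection, and it is a spin factor of dimension $n\ge3$. The norm of the spin factor $\C^n$ is invariant under sign changes of the coordinates, so the projection onto the first three coordinates is contractive. Finally, the spin factor $\C^3$ is isometric to $\Sym$. By Corollary~\ref{co:complemented}, (i) fails.

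Assume (ii). Given $x\in\overline\Omega$, write
\[
\Omega=\Omega'\times\Omega_1\times\dots\times\Omega_k,\qquad x=(x',\zeta_1,\dots,\zeta_k),
\]
where $x'\in\Omega'$, the $\Omega_j$ are Euclidean balls, and $\zeta_j\in\partial\Omega_j$. Let $0\notin\Cl(f,x)$ and $\varphi\in\MM_x$. We must show that $\varphi(f)\ne0$.

A bounded holomorphic function on a product is a holomorphic function of one variable with values in $H^\infty$ of the other. Bounded linear operators between $H^\infty$ spaces may therefore be applied in one variable at a time. Put $f_0=f(x',\cdot)$. Applying (A) in each factor of $\Omega'$ gives $\varphi(f)=\varphi(f_0)$.

There are neighborhoods $U_j$ of $\zeta_j$ such that $1/f_0$ is bounded on $\prod(\Omega_j\cap U_j)$. Choose $\chi_j\in C_c^\infty(U_j)$ equal to $1$ near $\zeta_j$, and put
\[
L_jh=\chi_jh-K(h\bar\partial\chi_j)+K(h\bar\partial\chi_j)(\zeta_j).
\]
By (B), $L_j$ is bounded from $H^\infty(\Omega_j\cap U_j)$ to $H^\infty(\Omega_j)$, and near $\zeta_j$
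\[
|L_jh(z)-h(z)|\le C\|h\|_\infty|z-\zeta_j|^{1/2}.
\]
Hence $g=L_1\cdots L_k(1/f_0)$ is bounded and holomorphic on $\prod\Omega_j$, and $f_0g\to1$ at $(\zeta_1,\dots,\zeta_k)$. With $p=\prod_j\frac12(1+\langle z_j,\zeta_j\rangle)$, we get $\|(f_0g-1)p^n\|_\infty\to0$. Since $\varphi(p)=1$, it follows that $\varphi(f_0)\varphi(g)=1$.
\end{proof}

\begin{rem}
By Schark's theorem and Corollary~\ref{co:complemented}, the only dimension in which the existence of a counterexample to Question~1 is left undecided is two. Our construction uses all three variables $t,w,z$, and we do not know the answer in that case.
\end{rem}

\end{document}
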